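# Nekhoroshev theorem in the thermodynamic limit for quasiperiodically forced lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an infinite lattice of rotators, in any dimension, with an analytic interaction of size $\varepsilon$ which may depend quasiperiodically on time. The initial actions are random, so the energy per site is of order one. We prove that, with probability close to one, all the actions in a box of size
$$T=\exp\left(c\,\frac{\log^2(1/\varepsilon)}{\log\log(1/\varepsilon)}\right)$$
stay within $\varepsilon^b$ of their initial values up to time $T$, for any $b<1/2$. An example shows that the statement is false when $c$ is large, so this scale is sharp. The proof applies the geometry of resonances of Bambusi, Barbieri, Giralt and Langella separately in each resonant region of the lattice.

## 1. Introduction

In this paper we prove a Nekhoroshev type theorem for infinitely many degrees of freedom, all of them excited, and we determine the scale of volumes on which it holds. We consider the Hamiltonian
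$$H=\sum_{x\in\mathbb Z^d}\big[h_x(p_x)+\varepsilon V_x(p,q,\nu_1t,\dots,\nu_mt)\big],\qquad (p_x,q_x)\in\mathbb R\times\mathbb T,\tag{1.1}$$
where $h_x$ is convex, $V_x$ involves only the sites near $x$, and $\nu$ is Diophantine. The autonomous case $m=0$ is included. The basic example is a lattice of rotators coupled by $\cos(q_x-q_y)$, possibly driven by an external field.

For $n$ convex degrees of freedom, Nekhoroshev's theorem gives stability times of order $\exp(\varepsilon^{-1/(2n)})$ [Nek, Loc, Pös]. This estimate becomes empty as $n\to\infty$. Indeed, Bourgain and Kaloshin [BK] found fast instability already for $n\sim\log(1/\varepsilon)$. What survives in the thermodynamic limit has been studied since the 1980s, beginning with [Way, BFG].

Long stability times are known for localized data or data of finite energy [BFG, BG]. At positive temperature, one can construct extensive adiabatic invariants [Car, CM], but these do not control individual actions. For disordered chains, energy is localized over arbitrary polynomial times [Huv, DHP].

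The closest result is due to De Roeck and Huveneers [DH]. For the autonomous rotator chain in the Gibbs state, they proved that the energy of an interval is almost conserved, in mean square, for times $\varepsilon^{-N}$ with any fixed $N$. They also bounded regularized thermal conductivities, and treated the discrete nonlinear Schrödinger chain. For driven extensive systems, the known bounds on heating, such as [ADHH, EHD], assume a large driving frequency.

Here we obtain an explicit superpolynomial time and control all the actions in a huge box simultaneously. We work in any dimension, need no invariant measure, and allow a forcing with frequency of order one. To the best of our knowledge, this is the first determination of the volume up to which Nekhoroshev stability persists for typical data.

We now sketch the proof. As in [DH], resonances are rare and gather in isolated clusters. In the autonomous case convexity and conservation of energy trap each cluster. Under a forcing, energy is no longer conserved, and there is no stationary Gibbs measure with which to estimate exceptional events at later times.

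We resolve this with the main idea of [BBGL], which concerns finitely many degrees of freedom and builds on [Bou]. One studies the divisors $k\cdot\omega+l\cdot\nu$ in the space of the frequencies $\omega$ alone. Each resonant plane has a center, near which the geometry is that of an autonomous system, and the Diophantine condition keeps parallel resonant planes apart. We give every cluster its own center. In the frame rotating with that center, the cluster has an almost conserved convex energy.

The construction tolerates about $\log(1/\varepsilon)/\log\log(1/\varepsilon)$ independent resonances in one cluster. Each of them costs a power of $\varepsilon$ in probability, and this produces the scale $T$. Conversely, we show that a constant multiple of this number of resonances can form a train of gears which transfers a momentum of order one.

The paper is organized as follows. Sect. 2 contains the statements. In Sect. 3 we construct the clusters and their centers, in Sect. 4 the approximate integrals, and in Sect. 5 we prove stability. Sect. 6 contains the example.

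## 2. Setting and main results

We write $|x|$ for the sup norm on $\mathbb Z^d$ and $B(x,R)$ for the corresponding ball. For Fourier indices, $|\cdot|$ is the $\ell^1$ norm. We fix $R\in\mathbb N$, $M\ge1$ and $\sigma,\Gamma,\tau>0$.

**Hypothesis 1:** $|\nu\cdot l|\ge\Gamma|l|^{-\tau}$ for all $l\in\mathbb Z^m\setminus\{0\}$.

**Hypothesis 2:** each $h_x$ is real analytic in the strip $|\operatorname{Im}p|<\sigma$, with $|h_x''|\le M$ there and $h_x''\ge1/M$ on $\mathbb R$. Each $V_x(p,q,\phi)$ depends only on $\phi\in\mathbb T^m$ and on the sites in $B(x,R)$. It is real analytic and bounded by $1$ when all its arguments have imaginary part less than $\sigma$ in modulus.

**Hypothesis 3:** the initial actions $p_x(0)$ are independent, with densities bounded by $M$.

The equations of motion are globally Lipschitz in the sup norm, so Picard iteration gives a global solution for every initial datum. We put $\omega_x=h_x'$ and
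$$\lambda:=\log(1/\varepsilon),\qquad T_c:=\exp\big(c\,\lambda^2/\log\lambda\big).$$

**Theorem 2.1.** *Assume Hypotheses 1, 2 and 3, and let $0<b<1/2$. There are $c,\varepsilon_*>0$, depending only on $b,d,m,R,M,\sigma,\Gamma,\tau$, with the following property. For $0<\varepsilon<\varepsilon_*$ and $T=T_c$, there is a set $\mathcal G$ of initial actions, of probability at least $1-T^{-10}$, such that for $p(0)\in\mathcal G$ and any initial angles*
$$|p_x(t)-p_x(0)|\le\varepsilon^b\qquad\text{for all } |x|\le T,\ |t|\le T.$$

In the autonomous case we also control the transport of energy. Let $H_x=h_x+\varepsilon V_x$. For $A\subset\mathbb Z^d$, let $\partial A$ be the set of sites of $A$ at distance one from the complement. If $\partial A$ is finite, the energy which has entered $A$ by time $t$ is
$$\Phi_A(t):=\int_0^t\sum_{x\in A,\ y\notin A}\{H_x,H_y\}\,ds .$$

**Theorem 2.2.** *In Theorem 2.1 let $m=0$, and put $\Omega:=1+\max_{|x|\le\lambda T}|\omega_x(p_x(0))|$. If $p(0)\in\mathcal G$ and $\partial A\subset B(0,T)$, then*
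$$|\Phi_A(t)|\le\varepsilon^b\,\Omega\,|\partial A|\qquad\text{for } |t|\le T.$$

**Corollary 2.3.** *Let $h_x(p)=p^2/2$ and let the initial actions be independent Gaussians at a fixed temperature. For any $b<1/2$ there is $c>0$ such that, for small $\varepsilon$ and every site $x$,*
$$\mathbb E\sup_{|t|\le T_c}|p_x(t)-p_x(0)|^2\le\varepsilon^{2b}.$$
*If $d=1$ and $m=0$, the same bound holds for the variation of the energy of any interval, whatever its length.*

The scale in Theorem 2.1 cannot be improved.

**Theorem 2.4.** *Let $h_x(p)=p^2/2$, $m=0$ and $R=2$. Let the initial data be independent, with standard Gaussian actions and uniform angles. There are $\sigma,C>0$ such that, for every small $\varepsilon$, some interaction satisfying Hypothesis 2 has the following property. With probability at least $1-1/T_C$,*
$$|p_x(t)-p_x(0)|\ge1\qquad\text{for some } |x|\le T_C\ \text{ and some } 0\le t\le\varepsilon^{-C}.$$

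We add a few comments. Finite lattices are included, with constants independent of their size, by taking $V_x=0$ outside a region. Corollary 2.3 covers the Gibbs states of the rotator lattice, since nothing is assumed about the angles.

Theorem 2.4 shows that the volume, and hence the probability estimate, is sharp up to the value of $c$. It does not show that one prescribed site moves by time $T_C$. The heuristic analysis of a related chain in [Bas] suggests that this also happens after a time exponential in a power of $\lambda$. We do not prove this, nor do we estimate the Green–Kubo conductivity.

## 3. Geometric construction

### 3.1 Preliminaries

We may assume $b\ge7/20$. Set $\eta:=(1/2-b)/3\le1/20$ and
$$r:=\Big\lfloor \frac{c_0\lambda}{\log\lambda}\Big\rfloor,\qquad K_0:=\lambda^2,\qquad K:=rK_0,\qquad D:=2Rr,$$
$$\theta:=\varepsilon^\eta,\qquad\rho:=\varepsilon^{1/2-\eta},\qquad\rho_+:=\varepsilon^{1/2-2\eta}.$$
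Throughout, $\varepsilon$ is small and constants depend only on the parameters listed in Theorem 2.1.

We have $\lambda^{Cr}\le\varepsilon^{-Cc_0}$. We choose $c_0$ so small that the finitely many quantities of the form $\lambda^{Cr}$ met below are at most $\varepsilon^{-\eta}$. Then we choose $c$ so that
$$T^{d+20}\le\theta^{-r}.\tag{3.1}$$

Until Lemma 5.4 we work in the cube $\mathcal X:=B(0,\lambda T)$, keeping only the $V_x$ with $B(x,R)\subset\mathcal X$. Note that $|\mathcal X|\le T^{d+1}$. We write $\omega^0_x:=\omega_x(p_x(0))$.

For $j\ge1$, a *$j$-set* is a subset of $\mathcal X$ with at most $j(2R+1)^d$ sites and diameter at most $2Rj$. A $0$-set is a single site. If an $i$-set meets a $j$-set, their union is an $(i+j)$-set.

A *harmonic* is a vector $v=(k,l)\in\mathbb Z^{\mathcal X}\times\mathbb Z^m$ with $|v|\le K$, whose support $\operatorname{supp}k$ lies in an $r$-set. Its divisor is
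$$v(\omega):=k\cdot\omega+l\cdot\nu .$$
It is *active* if $k\ne0$ and $|v(\omega^0)|\le\varepsilon^b$.

### 3.2 Resonant clusters

We say that $p(0)\in\mathcal G$ if, for every $x\in\mathcal X$, the vectors $k$ of the active harmonics supported in $B(x,4Dr)$ span a space of dimension less than $r$.

**Lemma 3.1.** *The set $\mathcal G$ has probability at least $1-T^{-10}$.*

*Proof.* A harmonic supported in $B(x,4Dr)$ is specified by $l$ and by at most $r(2R+1)^d$ sites and values. So there are at most $\lambda^{Cr}\le\varepsilon^{-\eta}$ of them.

Fix $r$ of them with independent vectors $k$. Choose $r$ sites on which the corresponding minor is nonzero, hence at least $1$ in modulus, and condition on all other sites. The $r$ harmonics are all active on a set of the remaining frequencies of volume at most $(2\varepsilon^b)^r$. The $\omega^0_x$ are independent, with densities bounded by $M^2$. The probability of failure is therefore at most
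$$|\mathcal X|\,(2M^2\varepsilon^{b-\eta})^r\le T^{d+1}\varepsilon^{r/4}\le T^{-10}.\qquad\square$$

From now on $p(0)\in\mathcal G$ is fixed. Take the union of the supports of the active harmonics, and join two of its sites when their distance is at most $D$. The connected components are the *clusters*. The other sites of $\mathcal X$ are *free*. An $r$-set meets at most one cluster, and each active harmonic is supported in one cluster.

**Lemma 3.2.** *If $x$ belongs to a cluster $C$, then $C\subset B(x,4Dr)$. In particular $|C|\le\lambda^{2d}$, and the vectors $k$ of the active harmonics supported in $C$ span a space of dimension less than $r$.*

*Proof.* Otherwise $C$ contains sites $x_0,\dots,x_{r-1}$ with $4Di\le|x_i-x|\le4Di+D$. Choose an active harmonic whose support contains $x_i$, for each $i$. These supports are disjoint and lie in $B(x,4Dr)$. This contradicts $p(0)\in\mathcal G$. $\square$

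### 3.3 Resonant planes and their centers

The next lemma selects a resonant plane for each cluster. As its center we take the point nearest to the initial frequency. The arithmetic step is that of [BBGL], and the normalization of the radii by volumes comes from [Pös]. We write $\|\cdot\|_2$ for the Euclidean norm.

**Lemma 3.3 (Centers).** *For each cluster $C$ there are $\bar\omega_C\in\mathbb R^C$ and $\varrho_C\in[\rho,\rho_+]$ such that $\|\omega^0_C-\bar\omega_C\|_2\le\varrho_C$, and every active harmonic supported in $C$ satisfies*
$$v(\bar\omega_C)=0\qquad\text{or}\qquad|v(\bar\omega_C)|\ge4M^3K\varrho_C .\tag{3.2}$$

*Proof.* We construct active harmonics $v_1,v_2,\dots$ with independent vectors $k_i$, and points $\bar\omega_s$, such that
$$v_i(\bar\omega_s)=0\quad(i\le s),\qquad\|\omega_C^0-\bar\omega_s\|_2\le\varrho_s:=\frac{(5M^3K)^s\,\rho}{\operatorname{vol}(k_1,\dots,k_s)} .$$
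We start with $\bar\omega_0=\omega^0_C$ and $\varrho_0=\rho$. By Lemma 3.2, $s<r$ at every stage. The volume lies between $1$ and $K^s$, so $\rho\le\varrho_s\le\rho_+$.

Suppose that at stage $s$ an active harmonic $v=(k,l)$ satisfies $0<|v(\bar\omega_s)|<4M^3K\varrho_s$. We claim that $k$ is independent of $k_1,\dots,k_s$. If not, Cramer's rule and Hadamard's inequality give $\Delta k=\sum\Delta_ik_i$, with integers $\Delta\ne0$ and $\Delta_i$ of modulus at most $K^s$. Then
$$\Delta\,v(\bar\omega_s)=\nu\cdot l^*,\qquad l^*:=\Delta\, l-\sum_i\Delta_il_i,\qquad|l^*|\le rK^r .$$
The left side is nonzero, so $l^*\ne0$. Hypothesis 1 gives
$$|v(\bar\omega_s)|\ge\Gamma K^{-r}(rK^r)^{-\tau}\ge\varepsilon^\eta>4M^3K\rho_+,$$
a contradiction.

Let $k^\perp\ne0$ be the component of $k$ orthogonal to $k_1,\dots,k_s$, and put
$$v_{s+1}:=v,\qquad\bar\omega_{s+1}:=\bar\omega_s-v(\bar\omega_s)\,k^\perp/\|k^\perp\|_2^2 .$$
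All of $v_1,\dots,v_{s+1}$ vanish at $\bar\omega_{s+1}$. Since $\|k^\perp\|_2\le K$,
$$\|\omega^0_C-\bar\omega_{s+1}\|_2\le\varrho_s+\frac{4M^3K\varrho_s}{\|k^\perp\|_2}\le\frac{5M^3K\varrho_s}{\|k^\perp\|_2}=\varrho_{s+1}.$$
The construction must stop, and at that stage (3.2) holds. $\square$

For $x\in C$ put $\varrho_x:=\varrho_C$. For a free site put $\bar\omega_x:=\omega^0_x$ and $\varrho_x:=\rho$. Define $\bar p$ by $\omega_x(\bar p_x)=\bar\omega_x$, and for $0\le j\le r+1$ let
$$\mathcal D_j:=\Big\{p\in\mathbb C^{\mathcal X}:\ |p_x-\bar p_x|\le2M^2\varrho_x+\Big(1-\frac j{r+1}\Big)\rho\ \text{ for all }x\Big\}.$$
We denote by $\mathcal D$ the real part of $\mathcal D_{r+1}$. A harmonic is *resonant* if $v=0$, or if it is active and $v(\bar\omega)=0$.

**Lemma 3.4 (Small divisors).** *If $v$ is not resonant, then $|v(\omega(p))|\ge\rho$ on $\mathcal D_0$.*

*Proof.* On $\mathcal D_0$ we have $|\omega_x(p_x)-\bar\omega_x|\le3M^3\varrho_x$. If $v$ is active, the claim follows from (3.2). If $k\ne0$ and $v$ is not active, the divisor is at least $\varepsilon^b-4M^3K\rho_+\ge\rho$. If $k=0$, it is at least $\Gamma K^{-\tau}\ge\rho$. $\square$

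## 4. Analytic part

We construct approximate integrals algebraically, in the spirit of [GG]. Introduce actions $J$ conjugate to $\phi$, and put $H_0:=\sum_xh_x+\nu\cdot J$. Our sign convention is $\dot f=\{f,H\}$.

A *series* is a finite sum
$$F=\sum_{j=0}^r\sum_X\sum_vF_{j,X,v}(p)\,e^{i(k\cdot q+l\cdot\phi)} .$$
Here $X$ runs over $j$-sets, $|v|\le jK_0$ and $\operatorname{supp}k\subset X$. The coefficient $F_{j,X,v}$ is analytic on $\mathcal D_j$ and depends only on the actions in $X$. We call $j$ the *order* and $X$ the *support* of the term, and we regard the decomposition as part of the data. Define
$$\|F\|:=\sup_x\sum_j\theta^{-j}\sum_{X\ni x}\sum_v\ \sup_{\mathcal D_j}|F_{j,X,v}| .$$

Terms with disjoint supports commute. The bracket of terms with indices $(i,X,v)$ and $(j,Y,w)$, where $X\cap Y\ne\emptyset$, is given the index $(i+j,X\cup Y,v+w)$. We denote by $\operatorname{ad}_GF$ the series obtained from $\{F,G\}$ by discarding the orders above $r$.

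**Lemma 4.1.** *(i) One has $\|\operatorname{ad}_GF\|\le\lambda^6\rho^{-1}\|F\|\,\|G\|$.*

*(ii) If all supports of $F$ meet a set $E$, then for $p\in\mathcal D$ and real angles*
$$|F|\le|E|\,\|F\|,\qquad\sum_y\big(|\partial_{p_y}F|+|\partial_{q_y}F|\big)\le\lambda^6\rho^{-1}|E|\,\|F\| .$$
*For the part of $F$ of order $r$, both bounds hold with an additional factor $\theta^r$.*

*Proof.* Let $f,g$ be the coefficients of two terms, of orders $i,j$, with harmonics $(k,l)$ and $(k',l')$. Their bracket has coefficient
$$\mathrm i\,(f\,k\cdot\partial_pg-g\,k'\cdot\partial_pf).$$
If $k\ne0$ then $i\ge1$, so Cauchy's estimate applies to $g$ on $\mathcal D_{i+j}$ with a margin $\rho/(r+1)$. The same holds with the roles exchanged. So the coefficient is bounded by $2K(r+1)\rho^{-1}\sup|f|\sup|g|$.

Summing over intersecting supports whose union contains a given site costs a factor $2r(2R+1)^d$. This proves (i), since $K\le\lambda^3$ and $r\le\lambda$. Part (ii) follows from the same Cauchy estimate, by summing over the sites of $E$. $\square$

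Let $W_x$ be the truncation of $\varepsilon V_x$ to $|v|\le K_0$, regarded as a sum of terms of order one with support $B(x,R)$. Put $W:=\sum W_x$. By analyticity,
$$\|W\|\le C\varepsilon/\theta=C\theta\rho^2 .$$
The components of the vector field of $W$ are bounded by $C\varepsilon$. Those of the discarded part are bounded by $Ce^{-\sigma K_0/2}$.

**Lemma 4.2 (Normal form).** *There are series $G$ and $Z$, without terms of order zero, such that $Z$ contains only resonant harmonics and*
$$e^{\operatorname{ad}_G}(H_0+W)=H_0+Z,\qquad\|Z\|\le C\theta\rho^2,\qquad\|e^{\pm\operatorname{ad}_G}F-F\|\le\theta^{1/2}\|F\|$$
*for every series $F$.*

*Proof.* For a series $Y$ with only nonresonant harmonics, let $G$ be obtained by dividing each coefficient by $\mathrm i\,v(\omega(p))$. Then $\operatorname{ad}_GH_0=-Y$, and $\|G\|\le\|Y\|/\rho$ by Lemma 3.4. Moreover
$$e^{\operatorname{ad}_G}(H_0+W)=H_0-Y+\mathcal N(Y),\qquad\mathcal N(Y):=e^{\operatorname{ad}_G}W-\sum_{i\ge1}\frac{\operatorname{ad}_G^iY}{(i+1)!}.$$

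If $\|Y\|\le2\|W\|$, the operator $\operatorname{ad}_G$ has norm at most $C\lambda^6\theta\le\theta^{1/2}/2$. Hence $\|\mathcal N(Y)\|\le2\|W\|$.

Starting from $Y=0$, replace $Y$ repeatedly by the nonresonant part of $\mathcal N(Y)$. The order $j$ of $\mathcal N(Y)$ involves only lower orders of $Y$, so the iteration is stationary after $r$ steps. Take for $Z$ the resonant part of $\mathcal N(Y)$. $\square$

Multiply all terms of order $j$ by $\zeta^j$, where $\zeta$ is a formal parameter. A series $f$ is an *integral of the normal form* if $\{f,H_0+Z\}=0$ identically in $\zeta$.

**Lemma 4.3.** *Let $f$ be an integral of the normal form whose supports meet $E$, and put $\tilde f:=e^{-\operatorname{ad}_G}f$. Along any solution in $\mathcal X$, as long as $p(t)\in\mathcal D$,*
$$|\tilde f-f|\le\theta^{1/2}|E|\,\|f\|,\qquad\Big|\frac{d\tilde f}{dt}\Big|\le\theta^r|E|\,\|f\| .$$

*Proof.* The supports of $\tilde f$ meet $E$, which gives the first bound.

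Modulo $\zeta^{r+1}$, the map $e^{-\operatorname{ad}_G}$ preserves Poisson brackets. So $\{\tilde f,H_0+W\}$ has no terms of order at most $r$. It therefore equals $\{\tilde f_r,W\}$, where $\tilde f_r$ is the part of order $r$. Adding the contribution of the discarded harmonics and using Lemma 4.1(ii), we get
$$\Big|\frac{d\tilde f}{dt}\Big|\le C\lambda^6\rho^{-1}\big(\varepsilon\theta^r+e^{-\sigma K_0/2}\big)|E|\,\|f\| .$$
This is at most $\theta^r|E|\,\|f\|$, because $\theta^r=e^{-\eta r\lambda}$ and $r=o(\lambda)$. $\square$

## 5. Dynamical argument

A *block* is a cluster or a single free site. For a cluster $C$, let $Z_C$ be the sum of the terms of $Z$ whose support meets $C$. For a free site, let $Z_C:=0$. For every block define
$$f_C:=f_C^0+Z_C,\qquad f_C^0:=\sum_{x\in C}\big[h_x(p_x)-h_x(\bar p_x)-\bar\omega_x(p_x-\bar p_x)\big].$$
This is the energy of the block in the frame rotating with its center. It is used as a Lyapunov function, as in [BGa, Loc].

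**Lemma 5.1.** *Each $f_C$ is an integral of the normal form. So is each series which depends only on free actions.*

*Proof.* The series $Z$ does not depend on the angles of the free sites. This settles the second claim and the case of a free site.

Let $C$ be a cluster. Since a support meets at most one cluster, $f_C$ involves only $\phi$, the variables of $C$, and free actions. On the other hand, $Z-Z_C$ involves neither the variables of $C$ nor free angles. So $\{f_C,Z-Z_C\}=0$, and
$$\{f_C,H_0+Z\}=\{f_C^0,Z_C\}+\{Z_C,H_0\}=(\bar\omega\cdot\partial_q+\nu\cdot\partial_\phi)Z_C .$$
This vanishes term by term, since $v(\bar\omega)=0$ for resonant harmonics. $\square$

**Lemma 5.2.** *The solution in $\mathcal X$ satisfies $p(t)\in\mathcal D$ for $|t|\le T$. In particular $|p_x(t)-p_x(0)|\le4M^2\rho_+$.*

*Proof.* For each block, with $\varrho=\varrho_C$, convexity gives
$$\frac1{2M}\|p_C-\bar p_C\|_2^2\le f_C^0\le\frac M2\|p_C-\bar p_C\|_2^2 .$$
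Initially $\|p_C-\bar p_C\|_2\le M\varrho$, so $p(0)$ is interior to $\mathcal D$.

We have $\|f_C\|\le C\varrho^2$, $\|Z_C\|\le C\theta\varrho^2$ and $|C|\le\lambda^{2d}$. By Lemma 4.3 and (3.1), as long as $p(t)\in\mathcal D$ and $|t|\le T$,
$$|\tilde f_C-f_C^0|\le\varrho^2/4,\qquad|\tilde f_C(t)-\tilde f_C(0)|\le\varrho^2/4 .$$
Hence $f_C^0(t)\le(M^3/2+1)\varrho^2$, and
$$\|p_C(t)-\bar p_C\|_2^2\le3M^4\varrho^2<(2M^2\varrho)^2 .$$
This holds for all blocks, so the solution cannot reach the boundary of $\mathcal D$. $\square$

**Lemma 5.3.** *Let $m=0$ and $\emptyset\ne\partial A\subset B(0,T)$. For the solution in $\mathcal X$ and $|t|\le T$, the energy of $A\cap\mathcal X$ varies by at most $\frac12\varepsilon^b\Omega|\partial A|$.*

*Proof.* Write $A$ for $A\cap\mathcal X$, and subtract constants so that $h_x(\bar p_x)=0$. The series
$$F:=\sum_{x\in A}(h_x+W_x)$$
has norm at most $C\Omega\rho_+$. It differs from the energy of $A$ by at most $C|\mathcal X|e^{-\sigma K_0/2}\le T^{-1}$.

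Let $A'$ be the union of $A$ and the clusters which meet it. Define
$$f:=\sum_{x\in A'}h_x+\sum_{C\subset A'}Z_C+Z_A^0,$$
where $Z_A^0$ collects the terms of $Z$ whose support lies in $A$ and meets no cluster. Since $m=0$, the function $\bar\omega_C\cdot p_C$ commutes with $Z$ for every cluster. By Lemma 5.1, $f$ is an integral of the normal form.

The terms of $e^{\operatorname{ad}_G}F$ with support $X$ involve only terms of $F$ supported inside $X$. If $X\subset A$, they agree with those of $H_0+Z$, and hence with those of $f$. If $X\cap A'=\emptyset$, the terms of both series vanish. By Lemma 3.2, every remaining support meets the set $E$ of sites within distance $\lambda^2$ of $\partial A$.

The same is then true of the supports of
$$F-\tilde f=e^{-\operatorname{ad}_G}\big(e^{\operatorname{ad}_G}F-f\big).$$
Therefore $|F-\tilde f|\le C\lambda^{2d}|\partial A|\,\Omega\rho_+$. By Lemma 4.3, $\tilde f$ varies by at most $CT\theta^r|\mathcal X|\,\Omega\rho_+\le\Omega\rho_+$. Since $\rho_+=\theta\varepsilon^b$, the claim follows. $\square$

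To pass to the infinite lattice we use the standard finite speed of propagation, as in [MPPT].

**Lemma 5.4.** *The solutions in $\mathbb Z^d$ and in $\mathcal X$, with the same initial datum, differ by at most $e^{-T}$ for $|x|\le2T$ and $|t|\le T$.*

*Proof.* Lift the angles to $\mathbb R$. Let $w_j(t)$ be the largest difference over the sites with $|x|\le\lambda T-2Rj$. The forces are bounded and the $\omega_x$ are Lipschitz, so $w_0\le CT^2$.

For $|x|\le\lambda T-2R$ the two systems have the same equation at $x$. It is uniformly Lipschitz and involves only sites within distance $2R$. Hence
$$w_{j+1}(t)\le C\Big|\int_0^tw_j\,ds\Big|,\qquad w_j\le CT^2\,\frac{(CT)^j}{j!}.$$
Take $j=\lfloor(\lambda-2)T/(2R)\rfloor$. $\square$

*Proof of Theorems 2.1 and 2.2.* Theorem 2.1 follows from Lemmas 3.1, 5.2 and 5.4.

For Theorem 2.2, the integrand of $\Phi_A$ involves only sites in $B(0,2T)$. Along the two solutions, its Lipschitz constant is at most $C(\Omega+T)|\partial A|$. By Lemma 5.4, the two fluxes differ by at most $CT(\Omega+T)|\partial A|e^{-T}$. We conclude by Lemma 5.3. $\square$

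*Proof of Corollary 2.3.* The hypotheses are invariant under translations, so we take $x=0$. We apply the theorems with a slightly larger $b$.

Outside $\mathcal G$ we use the trivial bound $|p_0(t)-p_0(0)|\le CT$, which contributes at most $CT^{-8}$.

The energy of an interval changes by the difference of the fluxes into two half-lines. For a half-line ending at the origin, the trivial bound is $|\Phi_A|\le CT(\Omega+T)$. Also $\mathbb E\,\Omega^4\le C\log^2T$. By the Cauchy–Schwarz inequality, the complement of $\mathcal G$ contributes at most $CT^{-1}$. On $\mathcal G$ we use Theorem 2.2, and the larger $b$ absorbs the logarithm. $\square$

## 6. Optimality

We prove Theorem 2.4. Two trains of resonances act as gears, turning two fast rotations into two very slow angles. These angles steer a spin, whose reaction is the geometric magnetic force of Berry and Robbins [BR]. We arrange for the magnetic field to have constant sign, so that it turns the vector of the two fast momenta.

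### 6.1 The model

Let $N$ be a large absolute constant, and put
$$Q:=\lfloor\lambda^{1/2}\rfloor,\qquad n:=\lceil4N\lambda/\log Q\rceil+1\le C\lambda/\log\lambda .$$
Cut a coordinate axis into segments of $2n+2$ sites, with no interaction between different segments. Each segment consists of two *trains* of $n$ sites, separated by two central sites. We first describe an ideal Hamiltonian, in lifted angles.

**The trains.** Number the sites of a train $1,\dots,n$ towards the middle of the segment. Its potential is
$$\frac{\varepsilon^2}{2Q^2}\sum_{j<n}\xi_j^2,\qquad\xi_j:=q_j-Qq_{j+1}.$$
The kernel of this quadratic form is spanned by the unit vector $u$ proportional to $(1,Q^{-1},\dots,Q^{1-n})$. We have $u_1=1-o(1)$, and $\delta:=u_n\in[\varepsilon^{5N},\varepsilon^{4N}]$.

The Gram matrix of the forms $\xi_j$ is tridiagonal, with entries $1+Q^2$ and $-Q$. So the other normal modes have frequencies $\varpi_i=\varepsilon(1+O(1/Q))$.

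Put $P:=u\cdot p$ and $\psi:=\delta\,u\cdot q$. Then $\{\psi,P\}=\delta$, and $q_n=\psi+\chi$, where $\chi$ is linear in the oscillating modes. Collecting the two trains, we regard $P,\psi,\chi$ as vectors in $\mathbb R^2$. With $a$ the vector of complex amplitudes of all the oscillating modes, the energy of the trains is
$$\tfrac12|P|^2+H_g,\qquad H_g=\sum_i\varpi_i|a_i|^2,\qquad\text{and}\qquad|\chi|\le C\varepsilon^{-1/2}|a| .$$
In this section vectors carry the Euclidean norm. Define $\gamma=O(\varepsilon^{-2})$ by
$$\min_a\,(H_g+f\cdot\chi)=-\tfrac\gamma2|f|^2,\qquad f\in\mathbb R^2 .$$

**The spin.** The two central sites $(q',p')\in\mathbb R^2\times\mathbb R^2$ have potential $\varepsilon^2|q'|^2/2$. With $\boldsymbol\sigma$ the Pauli matrices, put
$$z:=(\varepsilon q'+\mathrm ip')/\sqrt{2\varepsilon}\in\mathbb C^2,\qquad S:=\tfrac12z^*\boldsymbol\sigma z\in\mathbb R^3 .$$
Then $\{S_1,S_2\}=S_3$ and cyclically. Also $|S|=|z|^2/2$, and the energy $\varepsilon|z|^2$ of the central sites commutes with $S$.

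**The coupling.** Let $\mathbf e:\mathbb T^2\to\mathbb S^2$ be the Weierstrass function with periods $2\pi$ and $2\pi\mathrm i$, viewed as a map to the Riemann sphere. It is real analytic. Its Jacobian
$$\mathcal F:=\mathbf e\cdot(\partial_1\mathbf e\times\partial_2\mathbf e)$$
has constant sign and finitely many zeros. Put
$$\kappa:=\delta^{1/4},\qquad\mu:=\kappa^3,\qquad g(w,S):=\mathbf e(w)\cdot S .$$
We couple the ends $w=\psi+\chi$ of the trains to the spin. The variables $(a,\psi,P,S)$ then evolve under
$$\mathcal K=H_g+\tfrac12|P|^2+\mu\,g(\psi+\chi,S)+\tfrac12\gamma\mu^2\,|\nabla_wg|^2(\psi+\chi,S).\tag{6.1}$$
The last term will cancel the elastic deformation of the trains.

**The actual interaction.** Choose a real trigonometric polynomial $\mathrm{sn}$ with $\mathrm{sn}(y)=y+O(y^{100N})$. In the potentials and the coupling above, replace each $\xi_j$ and each component of $q',p'$ by its image under $\mathrm{sn}$.

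The result is periodic in the angles, and each term involves at most four consecutive sites. Take $\sigma$ so small that $\mathbf e$ extends to the strip of width $2\sigma$. In the strip of width $\sigma$, each term is bounded by $\varepsilon^2e^{C\sqrt\lambda}=o(\varepsilon)$. So Hypothesis 2 holds.

As long as $|\xi_j|,|q'|,|p'|\le C\varepsilon$, the true equations for $(a,\psi,P,S)$ differ from those of (6.1) by at most $\mu^6$.

We write $O_*(Y)$ for a quantity bounded by $\varepsilon^{-C}Y$, with $C$ independent of $N$. For large $N$ we have $O_*(\kappa)=o(1)$.

### 6.2 Elimination of the oscillating modes

Write $X=(\psi,P,S)$. We work on the complex domain $|a|,|\bar a|,|\operatorname{Im}\psi|<\varepsilon$, $|P|,|S|<3$, which we shrink a bounded number of times.

**Lemma 6.1.** *There is a real Poisson map, $O_*(\mu)$-close to the identity together with its derivative, which transforms $\mathcal K$ into*
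$$H_g+\tfrac12|P|^2+Z(X,a)+\mathcal R.$$
*Here $Z=O_*(\mu)$ is analytic and invariant under $a\mapsto e^{\mathrm i\alpha}a$, and*
$$Z(X,0)=\mu\,g(\psi,S)+O_*(\mu^3)\tag{6.2}$$
*on the complex domain. The gradient of $\mathcal R$ is $O_*(\mu^6)$ wherever $|a|=O_*(\mu)$.*

*Proof.* Consider polynomials of degree at most $5$ in $(a,\bar a)$ with zero average under the rotation of $a$, in the sup norm on a ball. On this space the bracket with $\varepsilon|a|^2$ has an inverse of norm at most $C/\varepsilon$. The bracket with $H_g-\varepsilon|a|^2$ preserves the space and has norm at most $C\varepsilon/Q$. These bounds do not depend on $n$. So the bracket with $H_g$ is invertible, with inverse $O_*(1)$.

We perform five averaging steps. At step $j$ the part not yet normalized is $O_*(\mu^j)$. We put its Taylor tail of degree at least $6$ in $(a,\bar a)$ into $\mathcal R$, and the average of its Taylor polynomial into $Z$. We remove the rest by the time-one flow of a generator $G_j=O_*(\mu^j)$.

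Since $\{\frac12|P|^2,G_j\}=O_*(\delta\mu^j)$ and $\delta\le\mu$, the new terms are $O_*(\mu^{j+1})$. The terms left after five steps also go into $\mathcal R$. Each tail is $O_*(\mu|a|^6)$, and each flow moves $a$ by $O_*(\mu)$. This gives the bound on $\mathcal R$.

It remains to compute the value at $a=0$, where every $G_j$ vanishes. The part of the perturbation linear in $a$ is $L=\mu\nabla_wg\cdot\chi+O_*(\mu^2)$. The first step changes the value at $a=0$ by
$$\min_a\,(H_g+L)+O_*(\mu^3)=-\tfrac12\gamma\mu^2|\nabla_wg|^2+O_*(\mu^3).$$
This cancels the last term of (6.1). The later steps contribute $O_*(\mu^3)$. $\square$

### 6.3 The drift

Let $I:=\varepsilon^3$. Consider the following datum on a segment: the angles of both trains vanish, $p=u$ on the first train, $p=0$ on the second, and $z$ is chosen so that $S=I\mathbf e(0)$. We show that every datum within $\mu^2$ of it, in the sup norm, drifts before the time
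$$t_*:=\frac{A_0}{\delta^2I},$$
where $A_0$ is an absolute constant. Note that $\mu^3=\kappa\delta^2$, so $\mu^3t_*=O_*(\kappa)$.

We use the variables of Lemma 6.1 and put $s:=S/I$. The estimates below hold as long as $|a|=O_*(\mu)$ and $|P|,|s|\le2$. They improve these conditions, so by continuity they hold on $[0,t_*]$. The conditions also ensure $|\xi_j|,|q'|,|p'|\le C\varepsilon$.

Initially $|a|=O_*(\mu)$. By Lemma 6.1, $\frac d{dt}|a|=O_*(\mu^6)$, so $|a|$ changes by less than $\mu$. By rotation invariance, $Z(X,a)-Z(X,0)=O_*(\mu|a|^2)$, and the same holds for its derivatives in $X$. Thus (6.2) gives, up to errors $O_*(\mu^3)$,
$$\dot\psi=\delta P,\qquad\dot P_i=-\delta\mu I\,\partial_i\mathbf e\cdot s,\qquad\dot s=\mu\,\mathbf e\times s,\tag{6.3}$$
where $\mathbf e=\mathbf e(\psi)$.

**Step 1: the spin follows $\mathbf e$.** Put $\mathcal L:=P\cdot\partial_\psi$. As in superadiabatic theory [Ber], we construct vectors $\mathbf n_j(\psi,P)$, periodic in $\psi$ and polynomial in $P$. We take $\mathbf n_0=\mathbf e$, and require that $\mathbf n^{(j)}:=\sum_{i\le j}\kappa^i\mathbf n_i$ satisfy, as polynomials in $\kappa$,
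$$\kappa\mathcal L\mathbf n^{(j)}-\mathbf e\times\mathbf n^{(j)}=\kappa^{j+1}\mathcal L\mathbf n_j,\qquad|\mathbf n^{(j)}|^2=1+O(\kappa^{j+1}).$$
Taking the scalar product of the first identity with $\mathbf n^{(j)}$ shows that $\mathbf e\cdot\mathcal L\mathbf n_j=0$. So we can solve $\mathbf e\times\mathbf n_{j+1}=\mathcal L\mathbf n_j$. The component of $\mathbf n_{j+1}$ along $\mathbf e$ is then fixed by the second identity.

Let $\mathbf n:=\mathbf n^{(5)}$ and $y:=s-\mathbf n$. Since $\delta=\mu\kappa$ and $\mu\kappa^6=\mu^3$, equation (6.3) gives
$$\dot y=\mu\,\mathbf e\times y-\partial_P\mathbf n\,\dot P+O_*(\mu^3).$$
Here $|\partial_P\mathbf n|\le C\kappa$. Since $\partial_i\mathbf e\cdot\mathbf e=0$, we also have $|\dot P|\le C\delta\mu I(|y|+\kappa)+O_*(\mu^3)$. In both bounds $C$ is absolute. Therefore
$$\frac d{dt}|y|\le C\delta^2I\,(|y|+\kappa)+O_*(\mu^3).$$
Initially $y=O_*(\kappa)$, and $\delta^2It_*=A_0$. By Gronwall's inequality,
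$$s=\mathbf e(\psi)+O_*(\kappa)\qquad\text{on }[0,t_*].\tag{6.4}$$

**Step 2: the momentum turns.** Put $\mathbf b_i:=\mathbf e\times\partial_i\mathbf e$ and $\tilde P_i:=P_i+\delta I\,\mathbf b_i\cdot s$. We have $\mathbf b_i\cdot(\mathbf e\times s)=\partial_i\mathbf e\cdot s$. So (6.3) and (6.4) give
$$\frac{d\tilde P_i}{dt}=\delta^2I\,(\mathcal L\mathbf b_i)\cdot s+O_*(\mu^3)=\delta^2I\,\big[\mathbf e\cdot(\mathcal L\mathbf e\times\partial_i\mathbf e)+O_*(\kappa)\big].$$
Identifying $\mathbb R^2$ with $\mathbb C$, this reads $\frac d{dt}\tilde P=\delta^2I\,[\mathrm i\mathcal F(\psi)\tilde P+O_*(\kappa)]$. Hence
$$P(t)=e^{\mathrm i\alpha(t)}P(0)+o(1),\qquad\alpha(t):=\delta^2I\int_0^t\mathcal F(\psi)\,dt',\qquad P(0)=1+o(1).$$

On every time interval of length $1/\delta$, the point $\psi$ follows a unit segment up to an error $o(1)$. By compactness, the mean of $|\mathcal F|$ over unit segments is at least some $c_1>0$. Since $\mathcal F$ has constant sign, $|\alpha(t_*)|\ge c_1A_0/2$.

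Choose $A_0=2\pi/c_1$. Then $P=-1+o(1)$ at some time before $t_*$. Returning to the original variables, the action of the first site of the first train has changed by $2-o(1)$.

*Proof of Theorem 2.4.* We have $t_*\le\varepsilon^{-C}$. A given segment starts in the ball described above with probability at least
$$(c\mu^4)^{2n+2}\ge1/T_{C_1}$$
for some constants $c,C_1>0$. Different segments are independent. If $C\ge3C_1$, the box $B(0,T_C)$ contains at least $T_C/(2n+2)$ of them. The probability that none starts in the ball is at most
$$\exp\Big(-\frac{T_C}{(2n+2)\,T_{C_1}}\Big)\le\frac1{T_C}.\qquad\square$$
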